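# Positivity, contractivity and maximal regularity on $L^p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that maximal regularity does not extrapolate even for positive semigroups: every interval containing $2$ is the exact set of exponents for which some consistent positive analytic semigroup on $L^p(\mathbb R)$ has maximal regularity. For every $p\ne2$ we also construct a contractive analytic semigroup on $L^p$ without maximal regularity. So neither hypothesis can be removed from Weis's theorem on positive contractive semigroups. The second example is optimal. We prove that the negative generator of every contraction semigroup on $L^p$ has a bounded $H^\infty$-calculus of angle at most $\pi/2$, and that contractivity on an arbitrarily small sector implies maximal regularity.

## 1. Introduction

Throughout, $1<p<\infty$, spaces are complex, measures are $\sigma$-finite, and $\Sigma_\theta=\{z\neq0:|\arg z|<\theta\}$.

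A $C_0$-semigroup $T(t)=e^{-tA}$ on $X$ has *maximal regularity* if, for every $f\in L^2(0,1;X)$, the mild solution of $u'+Au=f$, $u(0)=0$, satisfies $u',Au\in L^2(0,1;X)$. It is *contractive* if $\|T(t)\|\le1$ for real $t\ge0$.

We write $\omega(A)$, $\omega_R(A)$ and $\omega_{H^\infty}(A)$ for the angles of sectoriality, R-sectoriality and the $H^\infty$-calculus. The semigroup is *bounded analytic of angle $\pi/2$* if it is analytic and bounded on every $\Sigma_\phi$ with $\phi<\pi/2$. This is equivalent to $\omega(A)=0$.

### Previously known results

Kalton and Lancien [KL] proved that there are analytic semigroups on $L^p$, $p\ne2$, without maximal regularity. Fackler [F14] constructed consistent analytic semigroups on $L^p(\mathbb R)$ that have maximal regularity only for $p=2$. The strongest version of this theorem known to me is in [F16]: any interval containing $2$ can be prescribed as the set of good exponents. By de Simon's Hilbert space theorem and interpolation, no other sets occur.

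Positive counterexamples were known on other Banach lattices. These include $\ell^p(\ell^q)$ with $p\neq q$, and $L^p$ with a different norm and order [F16], as well as non-UMD lattices such as $\ell^1(\ell^r)$ [LNVW].

In the other direction, Weis [W] proved that a bounded analytic semigroup on $L^p$ has maximal regularity if it is **both positive and contractive**. Lamberton [L] obtained maximal regularity for semigroups that are bounded analytic on $L^2$ and contractive on the whole scale $1\le p\le\infty$. Recently Egert, Giesselmann and Hoffmann [EGH] gave a direct, quantitative proof for real semigroups that are contractive on a sector, when $p$ is an even integer.

The following questions appear in Fackler's survey [F15], in the numbering of its arXiv version. To my knowledge they have remained open.

* **Problem 4.** Does positivity on $L^p$ alone imply R-analyticity (that is, maximal regularity), bounded imaginary powers, or a bounded $H^\infty$-calculus?
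* **Problem 3.** Does contractivity on $L^p$ alone imply these properties?
* **Problem 1.** Is $\omega_R(A)=\omega(A)$ for every R-sectorial operator on $L^p$?

The version of Problem 1 for $\omega_{H^\infty}$ is [HNVW, Problem P.13]. Kalton, Lorist and Weis [KLW, §6.4] gave a counterexample on a closed subspace of $L^p$.

### New results

The first theorem strengthens the extrapolation theorems of [F14] and [F16] by adding positivity for the usual order, with norms arbitrarily close to one.

**Theorem A.** *Let $\mathcal I\subset(1,\infty)$ be an interval containing $2$, possibly $\mathcal I=\{2\}$, and let $\varepsilon>0$. There are consistent $C_0$-semigroups $T_p(t)=e^{-tA_p}$ on $L^p(\mathbb R)$, $1<p<\infty$, bounded analytic of angle $\pi/2$, such that:*

1. *$T_p(t)$ is positive and $\|T_p(t)\|\le1+\varepsilon\max(p,p')$ for all $t\ge0$.*
2. *$T_p$ has maximal regularity if and only if $p\in\mathcal I$.*
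3. *For $p\notin\mathcal I$, the operator $A_p$ is not R-sectorial of any angle. It has neither bounded imaginary powers nor a bounded $H^\infty$-calculus.*

The next two theorems determine what contractivity gives. Theorem B assumes no positivity, and nothing about any other exponent.

**Theorem B.** *Let $e^{-tA}$ be a contractive $C_0$-semigroup on $L^p$. Then $A$ has a bounded $H^\infty(\Sigma_\theta)$-calculus for every $\theta\in(\pi/2,\pi)$, with a constant depending only on $p$ and $\theta$.*

*If the semigroup extends analytically to $\Sigma_\phi$, $0<\phi\le\pi/2$, with $\|e^{-zA}\|\le1$ there, then $\omega_{H^\infty}(A)\le\pi/2-\phi$ and the semigroup has maximal regularity.*

**Theorem C.** *Let $2<q<\infty$. There are consistent contractive $C_0$-semigroups $e^{-tA_p}$ on $L^p(0,1)$, $2<p\le q$, bounded analytic of angle $\pi/2$, none of which has maximal regularity. Each $A_p$ is invertible and*
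$$\omega(A_p)=0,\qquad \omega_R(A_p)=\omega_{H^\infty}(A_p)=\pi/2 .$$
*The adjoint semigroups have the same properties for $q'\le p<2$.*

**Corollary D.** *For every $p\ne2$ and every $\sigma\in(0,\pi)$ there is a sectorial operator $A$ on $L^p(0,1)$ with $\omega(A)=0$ and $\omega_R(A)=\omega_{H^\infty}(A)=\sigma$.*

Thus all parts of Problem 4 have a negative answer, even for analytic semigroups. Problem 3 has a positive answer for the $H^\infty$-calculus, hence for imaginary powers. It has a negative answer for R-analyticity, again even for analytic semigroups. Problem 1 and Problem P.13 have negative answers. The variants of Problem 1 that assume positivity are not addressed here.

## 2. Preliminaries

For a family $\mathcal T$ of operators between $L^p$-spaces, let $\mathcal R_p(\mathcal T)$ be the least $C$ such that
$$\Big\|\Big(\sum_i|T_if_i|^2\Big)^{1/2}\Big\|_p\le C\Big\|\Big(\sum_i|f_i|^2\Big)^{1/2}\Big\|_p$$
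for all finite choices of $T_i\in\mathcal T$ and $f_i$. The family is *R-bounded* if this is finite. The quantity $\mathcal R_p$ is subadditive and is unchanged by passing to closed absolutely convex hulls. Also $\mathcal R_{p'}(\mathcal T^*)=\mathcal R_p(\mathcal T)$.

The angle $\omega_R(A)$ is the infimum of those $\theta\in(\omega(A),\pi)$ for which $\{\lambda(\lambda-A)^{-1}:\lambda\notin\overline{\Sigma_\theta}\}$ is R-bounded. The operator is *R-sectorial* if such a $\theta$ exists.

A *bounded $H^\infty(\Sigma_\theta)$-calculus* means that $\|m(A)\|\le C\|m\|_\infty$ for all $m\in H_0^\infty(\Sigma_\theta)$, the bounded holomorphic functions with power decay at $0$ and $\infty$. The angle $\omega_{H^\infty}(A)$ is the infimum of such $\theta$.

We use three standard theorems on $L^p$; see also [KuW, HNVW].

* **(W)** An analytic $C_0$-semigroup has maximal regularity if and only if $\{T(z):z\in\Sigma_\phi,\ |z|\le1\}$ is R-bounded for some $\phi>0$. This holds if $\omega_R(A)<\pi/2$ [W].
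* **(KW)** If $A$ has a bounded $H^\infty$-calculus, then it is R-sectorial and $\omega_R(A)=\omega_{H^\infty}(A)$ [KW]. Injectivity is not needed, since $L^p=\ker A\oplus\overline{\operatorname{ran}A}$.
* **(CP)** If $A$ is sectorial and $\|A^{is}\|\le Ce^{\theta|s|}$ for all real $s$ and some $\theta<\pi/2$, then $A$ is R-sectorial [CP].

For $p\ge2$ and $a,x\in\mathbb C$ we also need
$$|a+x|^p-|a|^p-p|a|^{p-2}\operatorname{Re}(x\bar a)\ \asymp_p\ |x|^2|a|^{p-2}+|x|^p. \tag{2.1}$$
To see this, note that the real Hessian of $|z|^p$ has eigenvalues $p|z|^{p-2}$ and $p(p-1)|z|^{p-2}$. By Taylor's formula, the left side is comparable to $|x|^2\int_0^1(1-s)|a+sx|^{p-2}\,ds$. By homogeneity and compactness, the integral is comparable to $|a|^{p-2}+|x|^{p-2}$.

## 3. Positive semigroups: proof of Theorem A

As in [KL, F14], we use the multiplier $(2^k)$ along a chain of projections. Triangular perturbations were used to obtain positivity in [F16]. The new ingredient is a uniformly bounded chain of *positive* projections on $L^p$ with large R-bound.

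### 3.1. A dyadic operator

Fix $n\ge1$ and put $N=2^n$. Let $X=[0,1)$ and $Y=[0,1)\times\{0,\dots,n-1\}$, with Lebesgue measure on each copy of $[0,1)$. Let $J_j(x)$ be the half-open dyadic interval of length $2^{-j}$ containing $x$. Write $\langle f\rangle_J$ for the average of $f$ over $J$. Define
$$W:L^p(X)\to L^p(Y),\qquad Wf(x,j)=\langle f\rangle_{J_j(x)}.$$

Define labels with values in $\{1,\dots,N\}$ by
$$a(x)=N\sup J_n(x),\qquad b(x,j)=N\sup J_j(x).$$
If $y\in J_j(x)$, then $a(y)\le b(x,j)$. Hence $1_{\{b\le k\}}W1_{\{a>k\}}=0$, where indicators act by multiplication. Therefore
$$W_k:=W1_{\{a\le k\}}-1_{\{b\le k\}}W=1_{\{b>k\}}W1_{\{a\le k\}}$$
is a positive operator. It vanishes for $k=0$ and for $k\ge N$. For $1\le k<N$ and $s=k/N$,
$$W_kf(x,j)=1_{J_j(s)}(x)\,\langle f1_{[0,s)}\rangle_{J_j(s)} . \tag{3.1}$$

**Lemma 3.1.** *We have $\|W_k\|_{p\to p}\le2p'$ and*
$$\mathcal R_p\{W_k:k\ge0\}\le C_p\,n^{\max(1/p-1/2,\,0)},$$
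*with $C_p$ independent of $n$.*

*Proof.* Let $M$ be the dyadic maximal operator on $[0,1)$, and let $s=k/N$ with $1\le k<N$. The sets $E_j=J_j(s)\setminus J_{j+1}(s)$ are disjoint, and $|J_j(s)|=2|E_j|$. By (3.1) and Doob's inequality,
$$\|W_kf\|_p^p\le\sum_{j<n}|J_j(s)|\,\langle|f|\rangle_{J_j(s)}^p\le2\int(Mf)^p\le2(p')^p\|f\|_p^p .$$

For the R-bound we use the standard duality argument for sparse operators. Put
$$\mathcal S_kf=\sum_{j<n}\langle f\rangle_{J_j(s)}1_{J_j(s)}.$$
For $f,g\ge0$, the same sets $E_j$ give $\int g\,\mathcal S_kf\le2\int Mf\,Mg$. The Fefferman–Stein inequality [FS] says that $M$ is bounded on $L^r(\ell^2)$ for $1<r<\infty$. Applying it with $r=p$ and $r=p'$ gives $\mathcal R_p\{\mathcal S_k\}\le C_p$.

By (3.1), $\sum_j|W_kf(x,j)|\le\mathcal S_k|f|(x)$. So the function $F=(\sum_i|W_{k_i}f_i|^2)^{1/2}$ satisfies
$$\|F(x,\cdot)\|_{\ell^2_n}\le\Big(\sum_i\big(\mathcal S_{k_i}|f_i|(x)\big)^2\Big)^{1/2}.$$
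Now use $\|\cdot\|_{\ell_n^p}\le n^{\max(1/p-1/2,0)}\|\cdot\|_{\ell_n^2}$ and take $L^p$-norms in $x$. ∎

### 3.2. The building block

Let $c>0$. On $L^p(X\sqcup Y)$ put
$$U=\begin{pmatrix}I&0\\cW&I\end{pmatrix},\qquad
\Pi_k=U\begin{pmatrix}1_{\{a\le k\}}&0\\0&1_{\{b\le k\}}\end{pmatrix}U^{-1}
=\begin{pmatrix}1_{\{a\le k\}}&0\\cW_k&1_{\{b\le k\}}\end{pmatrix}.$$
These are positive projections with $\Pi_k\Pi_l=\Pi_{\min(k,l)}$, $\Pi_0=0$, and $\Pi_k=I$ for $k\ge N$. By Lemma 3.1,
$$\|\Pi_k\|\le1+2cp',\qquad \mathcal R_p\{\Pi_k\}\le1+C_p\,c\,n^{\max(1/p-1/2,0)}. \tag{3.2}$$

Set $A_{n,c}=\sum_{k=1}^N2^k(\Pi_k-\Pi_{k-1})$. For any function $F$ tending to $0$ at infinity, summation by parts gives
$$F(A_{n,c})=\sum_{k\ge1}\big(F(2^k)-F(2^{k+1})\big)\Pi_k . \tag{3.3}$$

Take $F(s)=e^{-zs}$. For $z=t>0$ the coefficients are nonnegative with sum $e^{-2t}$. For $z\in\Sigma_\phi$, $\phi<\pi/2$, their absolute values sum to at most $\int_0^\infty|z|e^{-s\operatorname{Re}z}ds\le1/\cos\phi$. Hence
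$$e^{-tA_{n,c}}\ge0,\qquad \|e^{-tA_{n,c}}\|\le(1+2cp')e^{-2t},\qquad \sup_{z\in\Sigma_\phi}\|e^{-zA_{n,c}}\|\le\frac{1+2cp'}{\cos\phi}, \tag{3.4}$$
and
$$\mathcal R_p\{e^{-zA_{n,c}}:z\in\Sigma_\phi\}\le\frac{1+C_p\,c\,n^{\max(1/p-1/2,0)}}{\cos\phi}. \tag{3.5}$$

We now prove the matching lower bound. Let $J$ be a dyadic interval of length $2^{-j}$ with $0\le j<n$. Let $k_J/N$ be its midpoint, and let $f_J=(1_J,0)$. By (3.1), $\Pi_{k_J}f_J=c/2$ on $J\times\{j\}$. These sets cover $Y$, which has measure $n$. Thus
$$\Big\|\Big(\sum_J|\Pi_{k_J}f_J|^2\Big)^{1/2}\Big\|_p\ge\frac c2\,n^{1/p},
\qquad
\Big\|\Big(\sum_J|f_J|^2\Big)^{1/2}\Big\|_p=n^{1/2}.$$

By (3.3) and positivity, for $k\geq1$ and $0<\gamma\le1$,
$$e^{-2^{-k}A_{n,c}}\ge(e^{-1}-e^{-2})\Pi_k,\qquad
(I+2^{-k\gamma}A_{n,c}^\gamma)^{-1}\ge\Big(\frac12-\frac1{1+2^\gamma}\Big)\Pi_k .$$
Since the $f_J$ are nonnegative, it follows that
$$\mathcal R_p\{e^{-tA_{n,c}}:0<t\le1\}\gtrsim c\,n^{1/p-1/2},\qquad
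\mathcal R_p\{(I+tA_{n,c}^\gamma)^{-1}:t>0\}\gtrsim_\gamma c\,n^{1/p-1/2}. \tag{3.6}$$

### 3.3. Assembling the blocks

Given $0<c_n\le\varepsilon/2$, form the $\ell^p$-direct sum $T(z)=\bigoplus_ne^{-zA_{n,c_n}}$. By (3.4) and the density of finite sums of blocks, this is a positive, exponentially stable $C_0$-semigroup $e^{-tA}$ on every $L^p$. It is consistent in $p$, bounded analytic of angle $\pi/2$, and satisfies $\|T(t)\|\le1+\varepsilon p'$.

The R-bound of a block diagonal family is the supremum of the R-bounds of its blocks. So (3.5), (3.6) and (W) show that maximal regularity holds on $L^p$ exactly when
$$\sup_n c_n\,n^{1/p-1/2}<\infty. \tag{3.7}$$
If (3.7) fails, then by (3.6) no power $A^\gamma$ with $0<\gamma\le1$ is R-sectorial.

Let $\alpha=\inf\mathcal I\in[1,2]$ and choose
$$c_n=\frac\varepsilon2\begin{cases}n^{1/2-1/\alpha},&\alpha\in\mathcal I,\\[2pt] \min\{1,\ n^{1/2-1/\alpha}\log(n+1)\},&\alpha\notin\mathcal I.\end{cases}$$
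In the second case $\alpha<2$. In both cases (3.7) holds exactly for $p\in\mathcal I\cup[2,\infty)$.

Apply the same construction to the interval $\{p':p\in\mathcal I\}$ and take adjoints. This gives a second positive semigroup, with norm at most $1+\varepsilon p$, whose set of good exponents is $\mathcal I\cup(1,2]$.

The direct sum of the two semigroups satisfies assertions 1 and 2. Its measure space is a countable disjoint union of unit intervals, which we identify with $\mathbb R$.

Finally, let $p\notin\mathcal I$. Then no $A_p^\gamma$ with $0<\gamma\le1$ is R-sectorial. By (KW), $A_p$ has no bounded $H^\infty$-calculus. If $A_p$ had bounded imaginary powers, they would form a $C_0$-group, and (CP) would apply to $A_p^\gamma$ for small $\gamma$. This contradiction proves assertion 3. ∎

## 4. Contraction semigroups: proof of Theorem B

We compare $\|v\|_p^p$ with a square function weighted by the Poisson extension of $v$. For diffusion semigroups such expressions go back to Stein [S]. The idea of recovering the norm from its dissipation along an orbit and then polarizing was suggested by [EGH]. Here the scalar inequality (2.1) takes the place of positivity and of the assumption that $p$ is even.

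### 4.1. Reductions and notation

By duality we may assume $p\ge2$. We may also assume that $A$ is bounded and that $T_r=e^{-rA}$ decays exponentially. Indeed, the shifted Yosida approximations $A_\eta=\eta+A(I+\eta A)^{-1}$ are bounded and satisfy $\|e^{-rA_\eta}\|\le e^{-\eta r}$. For $m\in H_0^\infty(\Sigma_\theta)$, dominated convergence in the Cauchy integral gives $m(A_\eta)\to m(A)$ strongly as $\eta\downarrow0$. All implicit constants below are independent of $A$.

We use the subordination formulas
$$B:=A^{1/2}=\frac1{2\sqrt\pi}\int_0^\infty(I-T_r)\frac{dr}{r^{3/2}},\qquad
P_t:=e^{-tB}=\frac t{2\sqrt\pi}\int_0^\infty e^{-t^2/(4r)}\,T_r\,\frac{dr}{r^{3/2}}. \tag{4.1}$$
The second kernel is a probability density. So $P_t$ is a contraction, and it decays exponentially in $t$.

Write $\|\cdot\|=\|\cdot\|_p$ and
$$[x,f]=\operatorname{Re}\int x\bar f|f|^{p-2},\qquad \Phi(f,x)=\int\big(|x|^2|f|^{p-2}+|x|^p\big).$$
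Integrating (2.1) gives
$$\|f+x\|^p-\|f\|^p-p[x,f]\asymp_p\Phi(f,x). \tag{4.2}$$
Also,
$$\frac d{dt}\|P_tf\|^p=-p[BP_tf,P_tf]. \tag{4.3}$$

### 4.2. An upper estimate

Call a family $(G_t)_{t>0}$ *admissible with constant $K$* if
$$G_t=\int_0^\infty k_t(r)(I-T_r)\,dr,\qquad |k_t(r)|\le K\min\{t^{-2},\ t\,r^{-3/2}\},$$
with $k$ jointly measurable. Note that $\int_0^\infty|k_t(r)|\,dr\le3K$. By (4.1), the family $(I-P_t)$ is admissible with an absolute constant.

**Lemma 4.1.** *If $(G_t)$ is admissible with constant $K$, then for all $v,h\in L^p$,*
$$\int_0^\infty\Phi(P_{2t}v,\,G_tP_th)\,\frac{dt}t\lesssim_{p,K}\|h\|^2\|v\|^{p-2}+\|h\|^p .$$

*Proof.* Apply (4.2) with $x=T_rf-f$. Since $\|T_rf\|\le\|f\|$, we get
$$\Phi(f,(I-T_r)f)\lesssim[(I-T_r)f,f].$$
Replace $f$ by $P_tf$ and integrate, using (4.1) and (4.3):
$$\int_0^\infty\!\!\int_0^\infty\Phi\big(P_tf,(I-T_r)P_tf\big)\frac{dr}{r^{3/2}}\,dt\lesssim\|f\|^p . \tag{4.4}$$

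Next we polarize. For complex numbers $a,b,x,y$,
$$(|x|+|y|)^2(|a|+|b|)^{p-2}\lesssim_p\sum_{j=-1}^1|x+jy|^2\,|b+ja|^{p-2}.$$
This follows from homogeneity and compactness: if $(x,y)$ and $(a,b)$ are nonzero, each of $x+jy$ and $b+ja$ vanishes for at most one $j$, so the right side is positive. Use this pointwise with
$$x=(I-T_r)P_th,\qquad y=(I-T_r)P_tv,\qquad b=P_th,\qquad a=P_tv,$$
and apply (4.4) to $f=h+jv$ for $j=-1,0,1$. We obtain
$$\int_0^\infty\!\!\int_0^\infty\Phi\big(P_tv,(I-T_r)P_th\big)\frac{dr}{r^{3/2}}\,dt\lesssim\|h\|^p+\|v\|^p .$$

For $s\in\{2,p\}$, Hölder's inequality gives, almost everywhere,
$$|G_tf|^s\le(3K)^{s-1}K\,t\int_0^\infty|(I-T_r)f|^s\frac{dr}{r^{3/2}}.$$
Therefore
$$\int_0^\infty\Phi(P_tv,G_tP_th)\frac{dt}t\lesssim\|h\|^p+\|v\|^p . \tag{4.5}$$

Taking $G_t=I-P_t$ and $h=v$ in (4.5) yields
$$\int_0^\infty\|P_tv-P_{2t}v\|^p\,\frac{dt}t\lesssim\|v\|^p.$$
Young's inequality gives $\Phi(f',x)\lesssim\Phi(f,x)+\|f-f'\|^p$. So (4.5) also holds with $P_{2t}v$ in place of $P_tv$.

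Apply that estimate to unit vectors $v,h$ and rescale. The two terms of $\Phi$ are homogeneous in $(h,v)$ of degrees $(2,p-2)$ and $(p,0)$, which gives the claim. ∎

### 4.3. A lower estimate

**Lemma 4.2.** *For all $v\in L^p$,*
$$\|v\|^p\lesssim_p\int_0^\infty\Phi(P_tv,\,tBP_tv)\,\frac{dt}t .$$

*Proof.* For any linear contraction $S$, (4.2) gives
$$\|Sf\|^p+p[Sx,Sf]\le\|S(f+x)\|^p\le\|f+x\|^p\le\|f\|^p+p[x,f]+C_p\Phi(f,x).$$
Take $S=P_t$, $f=P_tv$ and $x=-2tBP_tv$. Put $\varphi(t)=\|P_tv\|^p$. By (4.3), $p[x,f]=2t\varphi'(t)$ and $p[Sx,Sf]=2t\varphi'(2t)$. Hence
$$\varphi(2t)-\varphi(t)+2t\varphi'(2t)-2t\varphi'(t)\le2^pC_p\,\Phi(P_tv,tBP_tv).$$

Integrate against $dt/t$. The function $\varphi$ is $C^1$ on $[0,\infty)$ and decreases to zero. The term $\varphi(2t)-\varphi(t)$ contributes $-\varphi(0)\log2$, by Frullani's formula. The other two terms contribute $-\varphi(0)$ and $2\varphi(0)$. So the left side integrates to $(1-\log2)\|v\|^p$, and $1-\log2>0$. ∎

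### 4.4. The functional calculus

Let $\theta\in(\pi/2,\pi)$ and $m\in H_0^\infty(\Sigma_\theta)$ with $\|m\|_\infty\le1$. Put
$$g_t(z)=2t\,z^{1/2}e^{-tz^{1/2}}m(z).$$
We claim that $(g_t(A))$ is admissible with a constant depending only on $\theta$.

Let $\nu=(\theta+\pi/2)/2$ and let $\Gamma=\partial\Sigma_\nu$ be positively oriented. For $\operatorname{Re}z<0$,
$$(z-A)^{-1}-z^{-1}=\int_0^\infty e^{rz}(I-T_r)\,dr.$$
By Cauchy's theorem, $\int_\Gamma g_t(z)\,dz/z=0$. Since $\int_\Gamma|g_t(z)|\,|dz|/|z|<\infty$, Fubini's theorem gives
$$g_t(A)=\int_0^\infty k_t(r)(I-T_r)\,dr,\qquad k_t(r)=\frac1{2\pi i}\int_\Gamma g_t(z)e^{rz}\,dz .$$
Dropping one or the other exponential factor below, we find
$$|k_t(r)|\le\frac2\pi\int_0^\infty t\sqrt s\;e^{-t\sqrt s\cos(\nu/2)}\,e^{-rs|\cos\nu|}\,ds\lesssim_\theta\min\{t^{-2},\ t\,r^{-3/2}\}.$$
This proves the claim.

Now let $h\in L^p$ and $v=m(A)h$. Then $2tBP_{2t}v=g_t(A)P_th$. By Lemma 4.2, with $t$ replaced by $2t$, and Lemma 4.1,
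$$\|v\|^p\lesssim\int_0^\infty\Phi\big(P_{2t}v,\,g_t(A)P_th\big)\frac{dt}t\lesssim\|h\|^2\|v\|^{p-2}+\|h\|^p .$$
If $\|v\|>\|h\|$, dividing by $\|v\|^{p-2}$ gives $\|v\|^2\lesssim\|h\|^2$. So in all cases $\|m(A)h\|\le C_{p,\theta}\|h\|$. This is the first assertion of Theorem B.

Suppose now that the semigroup is contractive on $\Sigma_\phi$, and let $0<\psi<\phi$. The first assertion and (KW) apply to $e^{\pm i\psi}A$, so $\omega_R(e^{\pm i\psi}A)\le\pi/2$. For small $\eta>0$, the two sets $e^{\mp i\psi}(\mathbb C\setminus\overline{\Sigma_{\pi/2+\eta}})$ cover $\mathbb C\setminus\overline{\Sigma_{\pi/2-\psi+\eta}}$. Hence $\omega_R(A)\le\pi/2-\psi$. Let $\psi\uparrow\phi$ and apply (KW) and (W). ∎

## 5. A contractive counterexample: proof of Theorem C

We first construct contraction semigroups that fix the constants and are uniformly analytic on $L^p$ for $p>2$, but not on $L^2$. We then take independent copies, so that R-bounds on $L^p$ control norms on $L^2$. This way of detecting the $L^2$-norm inside $L^p$ is in the spirit of Rosenthal [R].

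Increasing $q$, we may assume that $q\ge4$ is an even integer.

### 5.1. The building block

For $n\ge2$ and $H\ge2$, choose disjoint intervals in $[0,1)$ of lengths $H^{-1},\dots,H^{-n}$. Let $h_1,\dots,h_n$ be the $L^2$-normalized Haar functions of these intervals. They are real, orthonormal and have mean zero. Define
$$V_nf=\sum_{1\le j<k\le n}\Big(\int fh_k\Big)h_j .$$

We have $\|h_k\|_{r'}\|h_j\|_r=H^{-(k-j)(1/2-1/r)}$. So we can fix $H=H_n$ so large that
$$\|V_n\|_{r\to r}\le1/n\qquad\text{for all }r\ge2+1/n. \tag{5.1}$$
The operator $V_n$ is real and nilpotent. For real $v$, with $a_j=\int vh_j$,
$$2\int v\,V_nv=\Big(\sum_ja_j\Big)^2-\sum_ja_j^2\ge-\|v\|_2^2 . \tag{5.2}$$

Let $\mathbb Ef=\int_0^1 f$, regarded as a constant function. Then $V_n\mathbb E=\mathbb EV_n=0$. For $0<\delta\le1$ put
$$L_n=(I+\delta V_n)^{-1}(I-\mathbb E),\qquad S_n(z)=e^{-zL_n}.$$
Then $S_n(z)1=1$. By (5.2), $\|(I+\delta V_n)^{-1}\|_{2\to2}\le2$.

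**Lemma 5.1.** *There is $\delta=\delta(q)\in(0,1]$ such that the following hold.*

*(a) $\|S_n(t)\|_{p\to p}\le1$ for all $n$, all $t\ge0$ and all $2\le p\le q$.*

*(b) For $p>2$ and $\phi<\pi/2$ there are $C,c>0$, independent of $n$, such that*
$$\|S_n(z)\|_{p\to p}\le1+C\min\{|z|,e^{-c|z|}\}\qquad(z\in\Sigma_\phi).$$

*(c) For every $\phi\in(0,\pi/2)$, $\ \sup_n\sup_{z\in\Sigma_\phi}\|S_n(z)\|_{2\to2}=\infty$.*

*Proof of (a).* Write $V=V_n$. Given $f$, put $v=L_nf$. Then $\mathbb Ev=0$ and $f=\mathbb Ef+v+\delta Vv$. By (5.2),
$$\operatorname{Re}\int\bar vf\ge(1-\delta/2)\|v\|_2^2\ge0,$$
so $S_n(t)$ is contractive on $L^2$.

By the Lumer–Phillips and Riesz–Thorin theorems, it remains to prove that
$$D:=\operatorname{Re}\int\bar v\,|f|^{q-2}f\ge0\qquad(f\in L^q).$$
By homogeneity and continuity we may assume $\mathbb Ef=1$. Since $q$ is even, we can write
$$Q(z):=|1+z|^{q-2}(1+z)-1=\ell(z)+R(z),\qquad \ell(z)=(q-1)\operatorname{Re}z+i\operatorname{Im}z,$$
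where $R$ is a linear combination of monomials in $z,\bar z$ of degrees $2,\dots,q-1$. Because $\mathbb Ev=0$,
$$D=\operatorname{Re}\int\bar v\,Q(v)+\delta\operatorname{Re}\int\bar v\,\ell(Vv)+\operatorname{Re}\int\bar v\,\big(R(v+\delta Vv)-R(v)\big).$$
We estimate the three terms in turn.

By convexity of $|\cdot|^q$ and (2.1),
$$q\operatorname{Re}\big(\bar zQ(z)\big)\ge|1+z|^q-1-q\operatorname{Re}z\gtrsim_q|z|^2+|z|^q.$$
So the first term is at least $c_q(\|v\|_2^2+\|v\|_q^q)$, with $c_q>0$.

Since $V$ is real, applying (5.2) to $\operatorname{Re}v$ and $\operatorname{Im}v$ shows that the second term is at least $-\frac12\delta(q-1)\|v\|_2^2$.

Expanding the monomials and using Hölder's inequality and (5.1), we bound the modulus of the third term by
$$C_q\,\delta\sum_{r=3}^q\sum_{l=1}^{r-1}\int|v|^{r-l}|Vv|^l\le C_q'\,\delta\sum_{r=3}^q\|v\|_r^r\le C_q''\,\delta\,\big(\|v\|_2^2+\|v\|_q^q\big).$$
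Hence $D\ge0$ once $\delta$ is small, depending only on $q$. We fix such a $\delta$.

*Proof of (b).* The operator $K_n=(I+\delta V_n)^{-1}-I$ is nilpotent, and $\|K_n\|_{p\to p}\to0$ by (5.1). Moreover,
$$S_n(z)=\mathbb E+e^{-z}e^{-zK_n}(I-\mathbb E).$$
Put $c=\frac12\cos\phi$. For large $n$ we have $\|e^{-zK_n}\|\le e^{c|z|}$. For each of the finitely many remaining $n$, $e^{-zK_n}$ is a polynomial in $z$. Thus $\|S_n(z)-\mathbb E\|\le Ce^{-c|z|}$ on $\Sigma_\phi$, uniformly in $n$.

It follows that $S_n'(z)=-L_nS_n(z)$ is uniformly bounded on $\Sigma_\phi$, so also $\|S_n(z)-I\|\le C|z|$. Since $\|\mathbb E\|=\|I\|=1$, this proves (b).

*Proof of (c).* Let $|\zeta|=1$, $\zeta\ne1$, and put $\beta=\zeta/(1-\zeta)$. As $\zeta$ varies, $\beta$ runs through the line $\operatorname{Re}\beta=-\frac12$. Define
$$u_n=\sum_{j<n}\zeta^jh_j+\frac{\zeta^n}{1-\zeta}h_n .$$
Summing a geometric series gives
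$$(V_n-\beta)u_n=-\frac{\beta\zeta^n}{1-\zeta}h_n.$$
This is bounded in $L^2$, whereas $\|u_n\|_2\ge\sqrt{n-1}$.

Put $w=(1+\delta\beta)^{-1}$. Then
$$(L_n-w)u_n=-\delta w\,(I+\delta V_n)^{-1}(V_n-\beta)u_n,$$
so $\|(L_n-w)u_n\|_2=o(\|u_n\|_2)$. Since $\|L_n\|_{2\to2}\le2$, the exponential series gives $\|(S_n(z)-e^{-zw})u_n\|_2=o(\|u_n\|_2)$ for each fixed $z$. Therefore
$$\sup_n\|S_n(z)\|_{2\to2}\ge|e^{-zw}|.$$

As $\zeta$ varies, $\arg w$ takes every value in $(-\pi/2,\pi/2)$. So we can choose $\zeta$ and a ray in $\Sigma_\phi$ on which $\operatorname{Re}(zw)<0$. Along that ray $|e^{-zw}|\to\infty$. ∎

### 5.2. The infinite product

Let $\Omega=[0,1)^{\mathbb N}$ with the product measure. As a measure space it is isomorphic to $(0,1)$. Choose a sequence $(n(k))_{k\ge1}$ in which every integer $n\ge2$ occurs infinitely often. Define
$$T(z)=\bigotimes_{k\ge1}S_{n(k)}(2^kz),$$
where the $k$-th factor acts on the $k$-th variable.

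On functions of finitely many variables this is a finite product, because $S_n(z)1=1$. On such functions it is entire in $z$ and satisfies the semigroup law.

Let $2<p\le q$ and $z\in\Sigma_\phi$ with $\phi<\pi/2$. By Fubini's theorem and Lemma 5.1(b),
$$\|T(z)\|_{p\to p}\le\prod_{k\ge1}\Big(1+C\min\{2^k|z|,\ e^{-c2^k|z|}\}\Big).$$
The right side is bounded independently of $z$. By density, $T$ extends to consistent $C_0$-semigroups on $L^p(\Omega)$, bounded analytic of angle $\pi/2$. By Lemma 5.1(a) and Fubini's theorem, they are contractive.

Suppose that $T$ had maximal regularity on $L^p(\Omega)$. By (W), there would be $\phi\in(0,\pi/2)$ with
$$\rho:=\mathcal R_p\{T(z):z\in\Sigma_\phi,\ |z|\le1\}<\infty.$$
Fix $n$, $z\in\Sigma_\phi$ and $u\in L^\infty(0,1)$. Choose distinct indices $k_1,k_2,\dots$ with $n(k_i)=n$ and $2^{-k_i}|z|\le1$. The operator $T(2^{-k_i}z)$ maps $u(x_{k_i})$ to $(S_n(z)u)(x_{k_i})$. Hence, for every $N$,
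$$\Big\|\Big(\frac1N\sum_{i=1}^N|(S_n(z)u)(x_{k_i})|^2\Big)^{1/2}\Big\|_p\le\rho\,\Big\|\Big(\frac1N\sum_{i=1}^N|u(x_{k_i})|^2\Big)^{1/2}\Big\|_p .$$

Both $u$ and $S_n(z)u$ are bounded functions. Letting $N\to\infty$, the law of large numbers and bounded convergence give
$$\|S_n(z)u\|_2\le\rho\|u\|_2 .$$
This contradicts Lemma 5.1(c). So $T$ does not have maximal regularity.

Let $-A_p$ be the generator of $e^{-t}T(t)$ on $L^p(\Omega)$. This semigroup is contractive and bounded analytic of angle $\pi/2$, and by (W) it also fails maximal regularity. The operator $A_p$ is invertible and $\omega(A_p)=0$.

Theorem B and (KW) give $\omega_R(A_p)=\omega_{H^\infty}(A_p)\le\pi/2$. Strict inequality would imply maximal regularity by (W), so equality holds. All these properties pass to adjoints. This proves Theorem C. ∎

*Proof of Corollary D.* Take $A_p$ from Theorem C, or its adjoint version if $p<2$. Put $\gamma=2\sigma/\pi\in(0,2)$ and $A=A_p^\gamma$. By the scaling and composition rules for sectorial operators [H, §2.4], $\omega(A)=0$ and $m(A)=\tilde m(A_p)$, where $\tilde m(z)=m(z^\gamma)$.

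Whenever $\theta$ and $\gamma\theta$ lie in $(0,\pi)$, the map $m\mapsto\tilde m$ is an isometric bijection from $H_0^\infty(\Sigma_{\gamma\theta})$ onto $H_0^\infty(\Sigma_\theta)$. Hence $\omega_{H^\infty}(A)=\gamma\pi/2=\sigma$. By (KW), also $\omega_R(A)=\sigma$. ∎
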